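\documentclass[11pt,reqno]{amsproc}

\title[The inviscid limit for vortex sheets]{The inviscid limit for vortex sheets on Moore's time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\tilde}{\widetilde}
\def\RR{{\mathbb R}}\def\CC{{\mathbb C}}\def\TT{{\mathbb T}}\def\ZZ{{\mathbb Z}}
\def\DD{{\mathbb D}}\def\XX{{\mathbb X}}\def\YY{{\mathbb Y}}\def\MM{{\mathbb M}}
\def\QQ{{\mathbb Q}}\def\Ab{{\mathbb A}}
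\def\HH{{\mathcal H}}\def\DC{{\mathcal D}}\def\SC{{\mathcal S}}\def\II{{\mathcal I}}
\def\LL{{\mathcal L}}\def\NN{{\mathcal N}}\def\GG{{\mathcal G}}\def\OO{{\mathcal O}}
\def\eps{{\varepsilon}}
\def\bu{{\mathbf u}}
\def\bn{{\boldsymbol\nabla}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{abstract}
We study the Navier-Stokes equations in two and three dimensions, starting from a periodic vortex sheet which is analytic with radius $\tau_0$ and $\eps$-close to the flat sheet of unit strength. We show that the solutions stay bounded, and converge to the Birkhoff-Rott flow as the viscosity vanishes, up to the time $2\tau_0(1-C\eps)$. Only the value of $C$ can be improved. For a sinusoidal sheet of amplitude $a$, the limit thus holds up to time $2\log a^{-1}-2\log\log a^{-1}-\OO(1)$, which is within a bounded distance of the singularity time predicted by Moore.
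\end{abstract}

\maketitle

\section{Introduction}

We study the incompressible Navier-Stokes equations for the velocity field $\bu=(u,v)\in\RR^2\times\RR$,
\begin{align}
\partial_t\bu+\bu\cdot\bn\bu+\bn p=\nu\bn^2\bu,\qquad \bn\cdot\bu=0,
\label{eq:NS}
\end{align}
on $\DD=\{(x,y)\in\TT^2\times\RR\}$, where $\TT=\RR/2\pi\ZZ$. The symbol $\bn$ is the gradient in $(x,y)$, while $\nabla$, $\Delta$, $\dv$, and $\curl$ act in $x$ only.

Given $h\colon\TT^2\to\RR$ and $f\colon\TT^2\to\RR^2$, let $\SC[h]f$ be the bounded divergence free field on $\DD$ which has zero flux through horizontal planes, and which differs from $\frac12\sgn(y-h(x))(f(x),0)$ by the gradient of a function on $\DD$. If $\curl\gamma=0$, then $\bu^E=\SC[h]\gamma$ is irrotational away from the graph of $h$. It is the velocity of the vortex sheet with height $h$ and strength $\gamma$. This field is a weak solution of the Euler equations when $(h,\gamma)$ obeys the Birkhoff-Rott system
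\begin{align}
\partial_th=\bar v-\nabla h\cdot\bar u,\qquad \partial_t\gamma+\nabla(\gamma\cdot\bar u)=0,
\label{eq:BR}
\end{align}
where $(\bar u,\bar v)$ is the average of the two traces of $\bu^E$ on the graph. Both systems start from the same sheet:
\begin{align}
(h,\gamma)|_{t=0}=(h_0,\gamma_0),\qquad \bu|_{t=0}=\bu_0:=\SC[h_0]\gamma_0,\qquad \curl\gamma_0=0.
\label{eq:IC}
\end{align}
Planar flows correspond to data which are independent of $x_2$, with $\gamma_0$ parallel to $e_1=(1,0)$.

Near the flat sheet $(h,\gamma)=(0,e_1)$, the Kelvin-Helmholtz instability uses up an analyticity radius $\tau_0$ in time $2\tau_0$. We prove that \eqref{eq:BR} describes slightly viscous flows for essentially all of this time. A subscript $k\in\ZZ^2$ denotes a Fourier coefficient in $x$.

\begin{theorem}[\bf Inviscid limit on the sharp time scale]
\label{thm:main}
There is a universal constant $C_*\geq1$ with the following property. Let $\tau_0>0$ and $0<\eps\leq1/(2C_*)$, assume that
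\begin{align}
\sum_{k\in\ZZ^2}e^{\tau_0|k|}\big(|(\nabla h_0)_k|+|(\gamma_0-e_1)_k|\big)\leq\eps,
\label{eq:small}
\end{align}
and set
\begin{align}
T=2\tau_0(1-C_*\eps).
\label{eq:T}
\end{align}
Then \eqref{eq:BR} has a solution $(h,\gamma)$ on $[0,T]$ which is real-analytic in $x$, and for each $\nu\in(0,1]$ the system \eqref{eq:NS} has a unique bounded solution $\bu^\nu$ on $[0,T]$, with the data \eqref{eq:IC}. For $0<t\leq T$ we have
\begin{align}
\|\bu^\nu(t)-\bu^E(t)\|_{L^2(\DD)}\leq K(\nu t)^{1/4},
\label{eq:L2}
\end{align}
as well as the pointwise bounds
\begin{align}
|\bu^\nu-\bu^E|\leq K\big(\sqrt{\nu t}+\GG\big),\qquad
|\bn\times\bu^\nu|\leq\frac{K\GG}{\sqrt{\nu t}},\qquad
\GG:=\exp\left(-\frac{(y-h(t,x))^2}{16\nu t}\right).
\label{eq:pointwise}
\end{align}
The constant $K$ depends only on $\tau_0$ and $\eps$.
\end{theorem}

Bounded solutions are specified in Definition~\ref{def:sol}. Theorem~\ref{thm:rigorous} below also identifies the vorticity profile inside the layer, with an error $\OO(\sqrt\nu)$.

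\begin{corollary}[\bf Moore's problem]
\label{cor:Moore}
Let $h_0=a\sin x_1$ and $\gamma_0=e_1$, with $a>0$ small. Then the conclusions of Theorem~\ref{thm:main} hold up to the time
\begin{align*}
2\log\frac1a-2\log\log\frac1a-2C_*.
\end{align*}
\end{corollary}

Indeed, the sum in \eqref{eq:small} equals $ae^{\tau_0}$, so we may take $\eps=1/\log\frac1a$ and $\tau_0=\log\frac\eps a$.

\begin{remark}[\bf Optimality and scope]
The time \eqref{eq:T} cannot be replaced by any number larger than $2\tau_0/(1+\eps)$, since the sheet may by then have lost its $C^2$ regularity (cf.~Proposition~\ref{prop:sharp}). The rate \eqref{eq:L2} and the thickness $\sqrt{\nu t}$ are attained by the flat sheet. We do not prove that the sheet of Corollary~\ref{cor:Moore} becomes singular, and we make no claim about the inviscid limit after time $T$.
\end{remark}

\subsection{Vortex sheets as limits of regular flows}

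The system \eqref{eq:BR} is ill-posed in Sobolev spaces~\cite{CO89}. For analytic data it is locally well-posed, in two and three dimensions, by the work of Sulem, Sulem, Bardos, and Frisch~\cite{SSBF81}. Whether it describes a real fluid is a separate matter. In the plane, and for vorticity of one sign, the Navier-Stokes solutions converge along a subsequence to a weak Euler solution~\cite{Del91,Maj93}, but the argument does not identify the limit. Even the flat sheet is the initial value of infinitely many admissible weak solutions~\cite{Sze11}.

For the \emph{Euler} equations, Benedetto and Pulvirenti~\cite{BP92} derived \eqref{eq:BR} from thin, nearly flat layers of constant vorticity. Caflisch, Lombardo, and Sammartino~\cite{CLS20} treated analytic vorticities concentrated near a graph of small slope. More recently, Enciso, Fern\'andez, and Meyer obtained compactly supported layers around arbitrary analytic closed curves~\cite{EFM25}, and around analytic sheets in three dimensions~\cite{EFM26}. These theorems provide a time of validity which is uniform in the thickness, but they do not relate it to the life span of the sheet. For \emph{viscous} layers, formal asymptotic equations were derived in~\cite{Dha94,CS06}. The question of recovering \eqref{eq:BR} from \eqref{eq:NS} is raised in the introduction of~\cite{EFM25}.

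\subsection{The life span of a vortex sheet}

The best known prediction drawn from \eqref{eq:BR} is a long time one. For the data of Corollary~\ref{cor:Moore}, Moore~\cite{Moo79} found by a formal expansion that the curvature blows up at the time $t_c$ given by $1+t_c/2+\log t_c=\log(4/a)$. That is,
\begin{align*}
t_c=2\log\frac1a-2\log\log\frac1a+\OO(1).
\end{align*}
See~\cite{Kra86} for numerical evidence, and~\cite{TDS91} for a numerical comparison between viscous layers and regularized sheets. Caflisch and Orellana~\cite{CO86} proved that planar sheets which are $\eps$-close to the flat one, with analyticity radius $\tau_0$, live for a time $(2-o(1))\tau_0$ as $\eps\to0$. This gives the leading term of $t_c$. Solutions which do become singular were constructed in~\cite{DR88,CO89}.

These theorems concern the model \eqref{eq:BR} alone. The problem we address is whether the model remains faithful to \eqref{eq:NS} for so long. The viscous layer carries an $\OO(1)$ shear, has instabilities of its own, and obeys a Prandtl-type equation which loses a derivative. Any of these could end the approximation at a fraction of the life span of the sheet. Theorem~\ref{thm:main} rules this out for the class \eqref{eq:small}, and Corollary~\ref{cor:Moore} captures both unbounded terms of $t_c$.

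\subsection{The inviscid limit on the sharp time scale}

To reach the time \eqref{eq:T}, the analyticity radius may decay no faster than at the rate $\frac12+C\eps$. The sheet itself consumes the rate $\frac12$. We must therefore show that the flat viscous layer $\frac12\erf(y/\sqrt{4\nu t})$ amplifies the frequency $k$ by at most
\begin{align}
Ce^{|k|t/2},
\label{eq:goal}
\end{align}
with $C$ independent of $k$, $t$, and $\nu$.

The obstacle is the transport of the background vorticity by the normal velocity. This term is linear, is not small, and costs one tangential derivative. Ignatova and Vicol~\cite{IV16} met the same term, for the same error function profile, in their proof of almost global existence for the Prandtl equations. Building on~\cite{MW15}, they removed it with the \emph{linearly-good unknown} obtained by applying $\partial_z+z/2$ to the velocity, where $z$ is the heat self-similar variable. We transfer this idea from a wall to a free layer, together with their use of Gaussian weights.

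For waves that are long compared to the thickness, we first split off the slope and the circulation of the layer, and apply the good unknown to what is left. At leading order the linearized system becomes triangular, with diagonal blocks given by the two Kelvin-Helmholtz modes, a transport-diffusion operator, and a damped displacement. Thus the interior of the layer consumes no analyticity at this order, and the Kelvin-Helmholtz eigenvalues are simple. They persist at small positive thickness, where Howard's semicircle theorem~\cite{How61} bounds them by $\frac12$. For the remaining wavelengths we combine Howard's theorem with Lyapunov's classical construction of a quadratic functional, which we truncate so that it tolerates the diffusion. Squire's decomposition~\cite{Squ33} takes care of the third dimension.

The nonlinear problem is posed in a frame which follows the viscous layer. It is solved in Wiener-type algebras modeled on those of Duchon and Robert~\cite{DR88}. Self-similar variables and Gaussian spaces were used in a related way by Gallay~\cite{Gal11} for point vortices.

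\subsection*{Organization of the paper}
Section~\ref{sec:new} contains the layer equations, the good unknown, the norms, and the precise form of the result. The a priori estimates, including \eqref{eq:goal}, occupy Section~\ref{sec:apriori}. Stability and uniqueness are treated in Section~\ref{sec:unique}, existence and the limit $\nu\to0$ in Section~\ref{sec:exist}, and optimality in Section~\ref{sec:sharp}. Throughout, $C$ and $c$ are positive universal constants, while $K$ may depend on $\tau_0$ and $\eps$.

\section{The layer equations, the good unknown, and the main result}
\label{sec:new}

\subsection{The vorticity in a moving frame}

Let $f^\perp=(-f_2,f_1)$ and $\xi=\partial_yu-\nabla v$, so that $\bn\times\bu=(\xi^\perp,\omega_3)$. The horizontal part of the vorticity equation is
\begin{align}
\partial_t\xi+\nabla(u\cdot\xi)+\partial_y(v\xi+\omega_3u^\perp)=\nu\bn^2\xi.
\label{eq:xi}
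\end{align}
For a function $h(t,x)$ to be chosen, we pass to the variables $(x,Y)$ with $Y=y-h$, and in these variables we set
\begin{align*}
\eta=\nabla h,\qquad \alpha=u+v\eta,\qquad n=v-\eta\cdot u,\qquad \zeta=\curl\alpha.
\end{align*}
The chain rule gives
\begin{align}
\dv u+\partial_Yn=0,\qquad \xi=\partial_Y\alpha-\nabla v,\qquad \omega_3=\zeta+\eta\cdot\xi^\perp.
\label{eq:divcurl}
\end{align}
Since $(\eta\cdot\xi^\perp)u^\perp-(u\cdot\xi)\eta=-(\eta\cdot u)\xi$, equation \eqref{eq:xi} is equivalent to
\begin{align}
\partial_t\xi+\nabla(u\cdot\xi)+\partial_Y\big((n-\partial_th)\xi+\zeta u^\perp\big)=\nu\big((\nabla-\eta\partial_Y)^2+\partial_Y^2\big)\xi.
\label{eq:xi:Y}
\end{align}

We introduce the self-similar variables
\begin{align*}
\delta=\sqrt{\nu t},\qquad z=Y/\delta,\qquad \xi=\delta^{-1}\Omega(t,x,z),
\end{align*}
and write $\langle f\rangle=\int_\RR f\,dz$ and $\partial_z^{-1}f=\int_{-\infty}^zf$. Convolutions are taken in the normal variable. We require that $\curl\langle\Omega\rangle=0$, and we view the layer as a superposition of parallel sheets:
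\begin{align}
(u,v)(z)=\int_\RR\SC_{\delta(z-z')}\Omega(z')\,dz',\qquad \SC_Yf(x):=(\SC[h]f)(x,h(x)+Y).
\label{eq:BS}
\end{align}
This field is divergence free, and differs from $(\frac12\sgn*\Omega,0)$ by a gradient. Hence it has $\xi=\delta^{-1}\Omega$ and $\zeta=\partial_z^{-1}\curl\Omega$. The flat layer is given by $\eta=0$, $\Omega=Ge_1$, $u=Ue_1$, where
\begin{align*}
G(z)=\frac{1}{\sqrt{4\pi}}e^{-z^2/4},\qquad U(z)=\frac12\erf\left(\frac z2\right),\qquad U'=G.
\end{align*}

The frame is fixed by the choice
\begin{align}
\partial_th=\langle Gn\rangle+\nu\Delta h,\qquad h|_{t=0}=h_0.
\label{eq:h}
\end{align}
Let $\II f$ be the primitive of $f$ in $z$ for which $\langle G\,\II f\rangle=0$. By \eqref{eq:divcurl} we have $n-\langle Gn\rangle=-\delta\,\II\dv u$. The contribution of $\nu\Delta h$ to the left side of \eqref{eq:xi:Y} cancels the term $-\nu(\dv\eta)\partial_Y\xi$ on the right side. With $Lf=-\partial_z^2f-\frac12\partial_z(zf)$, we arrive at the \emph{layer equations}
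\begin{align}
(t\partial_t-\delta^2\Delta)\eta&=t\nabla\langle Gn\rangle,\label{eq:S:1}\\
(t\partial_t+L-\delta^2\Delta)\Omega&=|\eta|^2\partial_z^2\Omega-2\delta\,\eta\cdot\nabla\partial_z\Omega-t\nabla(u\cdot\Omega)+t\partial_z\big((\II\dv u)\Omega-\zeta u^\perp\big),\label{eq:S:2}\\
(\eta,\langle\Omega\rangle)|_{t=0}&=(\nabla h_0,\gamma_0).\label{eq:S:3}
\end{align}
The system is singular at $t=0$, and for bounded solutions no further data are needed. Integrating \eqref{eq:S:2} in $z$ gives
\begin{align}
(\partial_t-\nu\Delta)\langle\Omega\rangle=-\nabla\langle u\cdot\Omega\rangle.
\label{eq:mass}
\end{align}
We also allow $\nu=0$. In that case $\SC_{\delta(z-z')}$ stands for the one-sided limit $\SC_{0\pm}$, where $\pm$ is the sign of $z-z'$.

\subsection{The linearly-good unknown}

Let $\HH=L^2(\RR;e^{z^2/4}dz)$, with norm $\|\cdot\|$ and inner product $(\cdot,\cdot)$, and let
\begin{align*}
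\DC=\partial_z+\frac z2.
\end{align*}
Then $\DC G=0$, $\DC^*=-\partial_z$, and $L=\DC^*\DC$. The Hermite functions $\partial_z^lG$, $l\geq0$, are an orthogonal basis of eigenfunctions of $L$, with eigenvalues $l/2$. In particular,
\begin{align}
&\|\partial_zf\|^2=\|\DC f\|^2+\tfrac12\|f\|^2,\qquad (Lf,f)=\|\DC f\|^2\geq\tfrac12\|f-\langle f\rangle G\|^2,\label{eq:Poincare}\\
&L\partial_z=\partial_z(L+\tfrac12),\qquad \DC L=(L+\tfrac12)\DC.\label{eq:commute}
\end{align}
It follows that
\begin{align}
\|f\|+\|zf\|+\|e^{z^2/8}f\|_{L^\infty}\leq C\|\partial_zf\|,\qquad \|\partial_zf\|^2\leq\|f\|\,\|\partial_z^2f\|,
\label{eq:gauss}
\end{align}
and that $\|\partial_z^{-1}f\|\leq C\|f\|$ when $\langle f\rangle=0$.

To a scalar vorticity $w\in\HH$ we associate its circulation $m$, its inner velocity $\phi$, the \emph{good unknown} $g$, and the displacement $d$:
\begin{align}
m=\langle w\rangle,\qquad \phi=\partial_z^{-1}(w-mG),\qquad g=\DC\phi,\qquad d=\langle\phi\rangle.
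\label{eq:g}
\end{align}
The Hermite expansion shows that $w\mapsto(m,g,d)$ is an isomorphism from $\HH$ onto $\CC\times\HH\times\CC$. By \eqref{eq:commute}, it transforms $L$ into ${\rm diag}(0,L+1,\frac12)$. The cancellation of~\cite{IV16} takes the following form: if $\partial_z\Psi=\phi$, then
\begin{align}
U\partial_z\phi-G'\Psi=\partial_z(U\phi-G\Psi),\qquad \DC(U\phi-G\Psi)=Ug.
\label{eq:cancel}
\end{align}

\subsection{Tangentially analytic norms}

Given $\nu\geq0$, $\beta\in(0,1]$, and $\rho\geq(\frac12+\beta)T$, we define
\begin{align*}
\tau(t)=\rho-(\tfrac12+\beta)t,\qquad \kappa_k=\beta|k|+\nu|k|^2,\qquad \lambda_k(t)=1+\kappa_kt.
\end{align*}
For a function $f(t,x,z)$ and an integer $j\geq0$, let
\begin{align*}
\tilde f_k=e^{\tau(t)|k|}f_k,\qquad |f_k|_j=\sum_{l=0}^j\lambda_k^{(j-l)/2}\|\partial_z^lf_k\|.
\end{align*}
Functions of time are measured in the scale invariant norms
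\begin{align*}
[\varphi]_\infty=\sup_{0<t\leq T}|\varphi(t)|,\qquad [\varphi]_2=\sup_{0<t\leq T}\left(\int_{t/2}^t|\varphi(s)|^2\frac{ds}{s}\right)^{1/2},
\end{align*}
and we set
\begin{align*}
\|f\|_{\XX^j}=\sum_k\Big(\big[|\tilde f_k|_j\big]_\infty+\big[|\tilde f_k|_{j+1}\big]_2\Big).
\end{align*}
The space of multipliers $\MM^j$ is defined in the same way, with the $L^\infty_z$ norm in place of $\|\cdot\|$.

Our unknown is the pair $X=(\eta,w)$, where $w=\Omega-Ge_1$. We use the notation $|X_k|_j$ and $\|X\|_{\XX^j}$ for pairs too, the first component being measured as a multiplier, and we abbreviate $|X_k|=|\eta_k|+\|w_k\|$. The operator $L$ acts as zero on the first component. Let
\begin{align*}
\pi X=(\eta,\langle w\rangle).
\end{align*}
It is always understood that $\eta$ is a gradient and that $\curl\langle w\rangle=0$. A \emph{force} is a pair $F$ such that both components of $\pi F$ are gradients. Its norm is
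\begin{align*}
\|F\|_{\YY^j}=\sum_k\big[|\tilde F_k|_{j-1}\big]_2+\sum_{k\neq0}\left[\frac{|\pi\tilde F_k|}{\beta t|k|}\right]_\infty.
\end{align*}

\subsection{The main result}

\begin{definition}[\bf Bounded solutions]
\label{def:sol}
A bounded solution of \eqref{eq:NS} with datum $\bu_0$ is a distributional solution $\bu\in L^\infty((0,T)\times\DD)$ such that $\bn\bu\in L^2((0,T)\times\DD)$, $\bu-\bu_0\in L^\infty(0,T;L^2(\DD))$, and $\|\bu(t)-\bu_0\|_{L^2}\to0$ as $t\to0$.
\end{definition}

\begin{theorem}[\bf Uniform bounds and convergence of the profile]
\label{thm:rigorous}
There are universal constants $C_0$ and $C_*$ such that, under the hypotheses of Theorem~\ref{thm:main} and with $\beta=C_*\eps/4$ and $\rho=\tau_0$, the following is true. For every $\nu\geq0$, the system \eqref{eq:S:1}--\eqref{eq:S:3} has exactly one solution $X^\nu$ on $(0,T]$ with
\begin{align}
\|X^\nu\|_{\XX^3}\leq C_0\eps.
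\label{eq:uniform}
\end{align}
Moreover, for $\nu\leq1$ we have
\begin{align}
\sup_{0<t\leq T}\sum_ke^{\beta\tau_0|k|}\Big(|\eta^\nu_k-\eta^0_k|+\|\partial_z^2(\Omega_k^\nu-\Omega_k^0)\|\Big)\leq K\sqrt\nu.
\label{eq:converge}
\end{align}
\end{theorem}

With this choice of $\beta$ we have $(\frac12+\beta)T\leq(1-2\beta)\tau_0$, so that $\tau(T)\geq2\beta\tau_0$.

\section{A priori estimates}
\label{sec:apriori}

All constants in this section are independent of $\nu$, $\beta$, $\rho$, and $T$.

\subsection{Bounding the velocity in terms of the vorticity}

\begin{lemma}[\bf The velocity of a sheet]
\label{lem:BS}
If $\sum_k|\eta_k|\leq c$ and $\sum_k|f_k|<\infty$, then
\begin{align*}
(\SC_Yf)_k=\sum_{p\geq0}\ \sum_{k^0+\dots+k^p=k}\mathsf s_{k^0,\dots,k^p}(Y)[f_{k^0},\eta_{k^1},\dots,\eta_{k^p}],
\end{align*}
where the multilinear maps $\mathsf s$ obey, for $Y\neq0$,
\begin{align}
|\mathsf s_{k^0,\dots,k^p}(Y)|\leq C^{p+1},\qquad |\partial_Y\mathsf s_{k^0,\dots,k^p}(Y)|\leq C^{p+1}(|k^0|+\dots+|k^p|).
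\label{eq:symbols}
\end{align}
Across $Y=0$ the flux $n$ is continuous, while $u$ jumps by $Jf$, where $J=(I+\eta\otimes\eta)^{-1}$.
\end{lemma}

\begin{proof}
Let $V=(\alpha,v)$. Then $(u,n)=V+M(\eta)V$, with $M(\eta)V=(-v\eta,|\eta|^2v-\eta\cdot\alpha)$. Let $\QQ$ be the projection onto gradients in the variables $(x,Y)$, that is,
\begin{align*}
(\QQ V)_k=-\binom{ik}{\partial_Y}\frac{e^{-|k||Y|}}{2|k|}*(ik\cdot\alpha_k+\partial_Yv_k)\quad(k\neq0),\qquad (\QQ V)_0=(0,v_0).
\end{align*}
The definition of $\SC[h]f$ says that $V-(\frac12\sgn(Y)f,0)$ is a gradient, and that $(u,n)$ is divergence free with $n$ of mean zero. Equivalently,
\begin{align}
V=(I-\QQ)(\tfrac12\sgn(Y)f,0)-\QQ M(\eta)V.
\label{eq:Neumann}
\end{align}
On the mode $k$, each entry of $\QQ$ is a combination, with bounded coefficients, of the identity and of the convolutions with $|k|e^{-|k||Y|}$ and $|k|\sgn(Y)e^{-|k||Y|}$. These convolutions map the unit ball of $L^\infty$ to functions bounded by $C$, with Lipschitz constant $C|k|$. Iterating \eqref{eq:Neumann} therefore gives the series, and \eqref{eq:symbols} follows by induction on $p$. By \eqref{eq:divcurl}, $n$ is continuous and $\alpha$ jumps by $f$. The last claim follows since $u=J(\alpha-n\eta)$.
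\end{proof}

\subsection{The linearized equations}

We write \eqref{eq:S:1}--\eqref{eq:S:2} as
\begin{align}
\LL X=\NN(X),
\label{eq:abstract}
\end{align}
where $\LL$ is linear and $\NN$ collects the terms of degree at least two. On the zero mode, $\LL=t\partial_t+L$. Fix now $k\neq0$, drop the index $k$, and set
\begin{align*}
\mu=\delta|k|,\qquad E_\mu(z)=e^{-\mu|z|},\qquad b=-i\eta_1.
\end{align*}
Note that $t\partial_t\mu=\mu/2$. Let $w_\parallel$ and $w_\perp$ be the components of $w$ along $k/|k|$ and $k^\perp/|k|$. The constraint on $w$ reads $\langle w_\perp\rangle=0$.

By \eqref{eq:BS} and \eqref{eq:Neumann}, the linear part of $V$ is $(I-\QQ)(\frac12\sgn*w,0)+\QQ(0,\eta_1U)$. Since $G$ is even and $U$ is odd, the linear parts of $u$ and $\langle Gn\rangle$ are
\begin{align}
u_\parallel=\frac12(\sgn E_\mu)*w_\parallel+\frac b2E_\mu*G,\qquad u_\perp=\partial_z^{-1}w_\perp,\qquad \langle Gn\rangle=\frac i2\langle(E_\mu*G)w_\parallel\rangle.
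\label{eq:ulin}
\end{align}
Here $\sgn E_\mu$ is the function $\sgn(z)E_\mu(z)$. Let $\Psi=\II u_\parallel$. The linear part of the right side of \eqref{eq:S:2} is
\begin{align*}
-itk\,(Uw_1+Gu_1)+it|k|\partial_z(G\Psi e_1-Uu_\perp e_2).
\end{align*}
Taking components, we find that $\LL X=0$ is the system
\begin{align}
(t\partial_t+\mu^2)\eta&=-\tfrac12tk\langle(E_\mu*G)w_\parallel\rangle,\label{eq:lin:1}\\
(t\partial_t+L+\mu^2)w_\parallel&=-itk_1(Uw_\parallel-G'\Psi),\label{eq:lin:2}\\
(t\partial_t+L+\mu^2)w_\perp&=-it\partial_z(k_1Uu_\perp+k_2G\Psi).\label{eq:lin:3}
\end{align}
The case $\nu=0$ is obtained by setting $\mu=0$. The pair $Z=(b,w_\parallel)\in\CC\times\HH$ obeys a closed equation,
\begin{align}
(t\partial_t+L+\mu^2)Z=tk_1\Ab_\mu Z,\qquad \Ab_\mu Z=\Big(\frac i2\langle(E_\mu*G)w_\parallel\rangle,\ -i(Uw_\parallel-G'\Psi)\Big).
\label{eq:Z}
\end{align}
Since $|E_\mu|\leq1$ and $|\partial_\mu E_\mu|\leq|z|$, the operators $\Ab_\mu$ are uniformly bounded, and Lipschitz in $\mu\geq0$.

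For $\mu>0$ we may also return to a fixed frame, by means of $f=w_\parallel-bG'/\mu$. Define the Rayleigh operator
\begin{align*}
R_\mu f=Uf-G'\psi,\qquad \psi=-\frac1{2\mu}E_\mu*f,\qquad \psi''-\mu^2\psi=f.
\end{align*}
From \eqref{eq:ulin} we get $\Psi=\psi-\langle G\psi\rangle+bU/\mu$. It follows that in the coordinates $(b,f)$,
\begin{align}
\Ab_\mu(b,f)=\Big(\frac i2\langle(E_\mu*G)f\rangle,\ -iR_\mu f\Big).
\label{eq:conj}
\end{align}
As $LG'=G'/2$, we have $(t\partial_t+L)(G'/\mu)=0$. Hence \eqref{eq:Z} keeps its form in these coordinates.

\begin{lemma}[\bf Howard's bound~\cite{How61}]
\label{lem:Howard}
Set $R_\infty=U$. The operators $R_\mu-U$ are compact on $\HH$, and depend continuously on $\mu\in(0,\infty]$. Every non-real point $\varsigma$ of the spectrum of $R_\mu$ obeys $|\varsigma|<\frac12$.
\end{lemma}

\begin{proof}
The kernel $G'(z)E_\mu(z-z')/(2\mu)$ is Hilbert-Schmidt on $\HH$, and is continuous in $\mu\in(0,\infty]$ in that norm. By the Fredholm alternative, $\varsigma$ is an eigenvalue. The corresponding stream function $\psi$ lies in $H^2(\RR)$, and $\chi=\psi/(U-\varsigma)$ solves $((U-\varsigma)^2\chi')'=\mu^2(U-\varsigma)^2\chi$. Thus $\int(U-\varsigma)^2dP=0$, where $P$ is the probability measure proportional to $(|\chi'|^2+\mu^2|\chi|^2)dz$. The imaginary part of this identity gives $\re\varsigma=\int U\,dP$. The real part then gives $|\varsigma|^2=\int U^2dP<\frac14$.
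\end{proof}

\subsection{Long waves and the good unknown}

Let $(m,g,d)$ be the variables \eqref{eq:g} associated with $w_\parallel$. We regard them, as well as
\begin{align*}
a^0_\pm=b\pm im,
\end{align*}
as linear functions of $Z$. When $\mu=0$ we have $u_\parallel=\frac12\sgn*w_\parallel+\frac b2$. Since $U=\frac12\sgn*G$ and $\sgn$ is odd,
\begin{align*}
\langle Uw_\parallel-G'\Psi\rangle=\langle Uw_\parallel+Gu_\parallel\rangle=\frac b2.
\end{align*}
If moreover $b=m=0$, then $u_\parallel=\phi$, and \eqref{eq:cancel} gives $g(\Ab_0Z)=-iUg$ and $d(\Ab_0Z)=-i\langle U\phi\rangle$. By \eqref{eq:Poincare}, $|\langle U\phi\rangle|=|\langle U(\phi-dG)\rangle|\leq C\|g\|$. Therefore, for all $Z$,
\begin{align}
a^0_\pm(\Ab_0Z)=\pm\tfrac12a^0_\pm,\qquad g(\Ab_0Z)=-iUg+\OO(|b|+|m|),\qquad d(\Ab_0Z)=\OO(|b|+|m|+\|g\|).
\label{eq:triangular}
\end{align}

\begin{lemma}[\bf The Kelvin-Helmholtz amplitudes]
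\label{lem:KH}
For all sufficiently small $\mu\geq0$ there are numbers $\sigma_\pm(\mu)$ and bounded functionals $a_\pm^\mu$ on $\CC\times\HH$, which are Lipschitz in $\mu$, reduce to $\pm\frac12$ and $a^0_\pm$ at $\mu=0$, and obey
\begin{align*}
a^\mu_\pm(\Ab_\mu Z)=\sigma_\pm a^\mu_\pm(Z),\qquad |\sigma_\pm|\leq\tfrac12,\qquad |a_\pm^\mu(LZ)|\leq C\mu|Z|.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{eq:triangular}, in the coordinates $(a_+^0,a_-^0,g,d)$ the operator $\Ab_0$ is triangular, with diagonal $(\frac12,-\frac12,-iU,0)$. Hence $\pm\frac12$ are isolated and algebraically simple eigenvalues. Their Riesz projections continue to rank one projections for $\Ab_\mu$, which are Lipschitz in $\mu$. We let $a^\mu_\pm$ be the composition of $a^0_\pm$ with the corresponding projection. For $\mu>0$, \eqref{eq:conj} shows that $i\sigma_\pm$ is a non-real eigenvalue of $R_\mu$, so that $|\sigma_\pm|<\frac12$ by Lemma~\ref{lem:Howard}.

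To prove the last bound, write $a_\pm^\mu(Z)=\ell_*b+\langle\ell w_\parallel\rangle$, where $\ell_*\in\CC$ and $\ell\in L^2(e^{-z^2/4}dz)$ are Lipschitz in $\mu$. Let $H_\mu(z)=\frac12\int_0^{|z|}E_\mu$. When $b=0$ we have $\Psi=H_\mu*w_\parallel-\langle G\,H_\mu*w_\parallel\rangle$. Testing the eigenvalue equation on such $Z$ gives
\begin{align*}
(\sigma_\pm+iU)\ell=\frac i2\ell_*E_\mu*G+iH_\mu*\big(G'\ell-\langle G'\ell\rangle G\big).
\end{align*}
Here $G'\ell$ is Lipschitz in $\mu$ in every polynomially weighted $L^2$ space. Moreover, $H_\mu''$ is the Dirac mass minus $\frac\mu2E_\mu$, $|\partial_\mu H_\mu|\leq z^2$, and $|\sigma_\pm+iU|\geq\frac14$. Consequently $\ell$, $\ell'$, and $\ell''$ are Lipschitz in $\mu$ with values in $L^2((1+z^2)^{-3}dz)$. At $\mu=0$ the function $\ell=\pm i$ is constant, so $\ell'$ and $\ell''$ are $\OO(\mu)$ in this space. We conclude by noting that $a^\mu_\pm(LZ)=\langle(\frac z2\ell'-\ell'')w_\parallel\rangle$.
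\end{proof}

\subsection{Short waves}

\begin{lemma}[\bf Growth bound for short waves]
\label{lem:short}
Let $\mu_0>0$. If $Z$ solves \eqref{eq:Z} on $[s,t]$, and $\mu(s)\geq\mu_0$, then
\begin{align*}
|Z(t)|\leq C(\mu_0)\,e^{(|k_1|/2-\nu|k|^2)(t-s)}|Z(s)|.
\end{align*}
\end{lemma}

\begin{proof}
In this proof constants may depend on $\mu_0$. Multiplying $Z$ by $e^{\nu|k|^2t}$ removes the term $\mu^2Z$. Since $|Z|$ is comparable to $|b|+\|f\|$, and $|\partial_tb|\leq C|k_1|\|f\|$ by \eqref{eq:conj}, it suffices to bound the solutions of
\begin{align*}
t\partial_tf+Lf=t|k_1|\Lambda_\mu f,\qquad \Lambda_\mu=\mp iR_\mu,
\end{align*}
for either choice of the sign.

Fix $\mu_*\in[\mu_0,\infty]$ and let $\Lambda=\Lambda_{\mu_*}$. By Lemma~\ref{lem:Howard}, there is $\sigma\in(0,\frac12)$ such that the spectrum of the bounded operator $\Lambda$ lies in $\{\re<\sigma\}$. Hence
\begin{align*}
Q=2\sigma\int_0^\infty e^{-2\sigma r}e^{r\Lambda^*}e^{r\Lambda}\,dr=I+\int_0^\infty e^{-2\sigma r}e^{r\Lambda^*}(\Lambda+\Lambda^*)e^{r\Lambda}\,dr
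\end{align*}
is bounded and coercive, and
\begin{align*}
\re(Q\Lambda f,f)=\sigma(Qf,f)-\sigma\|f\|^2.
\end{align*}
Since $U$ is self-adjoint, $\Lambda+\Lambda^*$ is compact, and so is $Q-I$. Let $P_N$ be the orthogonal projection onto the first $N$ Hermite functions. Then $Q_N=I+P_N(Q-I)P_N$ converges to $Q$ in norm, and $Q_NL-L$ is bounded. For a fixed large $N$, and for all $\mu$ in a neighborhood of $\mu_*$, the operator $Q_N$ is therefore coercive and obeys
\begin{align*}
\re(Q_N\Lambda_\mu f,f)\leq\sigma(Q_Nf,f),\qquad \re(Q_NLf,f)\geq-C(Q_Nf,f).
\end{align*}
By compactness, $[\mu_0,\infty]$ splits into finitely many intervals, on each of which one such functional is available. While $\mu(t)$ stays in one of them, $(Q_Nf,f)^{1/2}$ grows at a rate of at most $\sigma|k_1|+C/t$. This is less than $|k_1|/2$ once $t|k_1|$ exceeds a fixed constant. Before that time we use the bound $\frac{d}{dt}\|f\|\leq C|k_1|\|f\|$, which costs a bounded factor. Since $\mu(t)$ is increasing, we change functionals only a bounded number of times, and the lemma follows.
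\end{proof}

\subsection{The sharp growth bound}

We now prove \eqref{eq:goal}, together with an inhomogeneous version. We still work on a single mode $k\neq0$, and write $\kappa=\kappa_k$.

\begin{proposition}[\bf No loss beyond the Kelvin-Helmholtz rate]
\label{prop:growth}
Let $\LL X=F$. If $F=0$ on $[s,t]$, then
\begin{align}
|\tilde X(t)|\leq Ce^{-\kappa(t-s)}|\tilde X(s)|.
\label{eq:hom}
\end{align}
If $X$ is bounded on $(0,T]$, then
\begin{align}
[\tilde X]_\infty\leq C\big(|\pi\tilde X(0)|+\Phi\big),\qquad \Phi:=[\tilde F]_2+\left[\frac{|\pi\tilde F|}{\beta t|k|}\right]_\infty.
\label{eq:inhom}
\end{align}
\end{proposition}

\begin{proof}
Let $D=t\frac d{dt}+\kappa t$. Passing from $X$ to $\tilde X$ replaces $t\partial_t+\mu^2$ by $D+\frac12t|k|$. We repeatedly use an elementary fact. If nonnegative functions obey $t\varphi'+c(1+t|k|)\varphi\leq t|k|\varphi_1+\varphi_2$, then
\begin{align}
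\varphi(t)\leq(s/t)^c\varphi(s)+C\sup_{[s,t]}\varphi_1+C[\varphi_2]_2.
\label{eq:ODE}
\end{align}

\emph{Step 1: the pair $Z$, while $\mu\leq\mu_0$.} For a small $\theta>0$, let
\begin{align*}
A=|a_+^\mu(\tilde Z)|+|a_-^\mu(\tilde Z)|,\qquad B=\|\tilde g\|+\theta|\tilde d|.
\end{align*}
For small $\mu_0$, the sum $A+B$ is comparable to $|\tilde Z|$. We apply the functionals $g$ and $d$ to the equation for $\tilde Z$, and use \eqref{eq:triangular} together with $\Ab_\mu-\Ab_0=\OO(\mu)$. The term $itk_1Ug$ is skew-adjoint, and $L$ acts on $(g,d)$ as $(L+1,\frac12)$. Therefore
\begin{align*}
DB+\tfrac12(1+t|k|)B\leq(C\theta+C_\theta\mu)t|k|B+C_\theta t|k|A+C|\tilde F|.
\end{align*}
We fix $\theta$, and then take $\mu_0$ small, to obtain
\begin{align}
DB+\tfrac14(1+t|k|)B\leq Ct|k|A+C|\tilde F|.
\label{eq:B}
\end{align}
Next we apply $a^\mu_\pm$. By Lemma~\ref{lem:KH}, the growth rate $\re(tk_1\sigma_\pm)$ does not exceed $\frac12t|k|$. The diffusion and the time dependence of $a_\pm^\mu$ both contribute $\OO(\mu|\tilde Z|)$. Since $a^0_\pm$ depends only on $(b,m)$, we get
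\begin{align}
DA\leq C\mu(A+B)+C|\pi\tilde F|+C\mu|\tilde F|.
\label{eq:A}
\end{align}
The point is that $\int\mu\,dt/t\leq2\mu_0$ in the present regime. By \eqref{eq:ODE} and \eqref{eq:B} with $s\to0$, we have $\sup B\leq C(\sup A+\Phi)$. Integrating \eqref{eq:A}, and using that $|\pi\tilde F|\leq\kappa t\Phi$, we find
\begin{align*}
\sup A\leq C|\pi\tilde X(0)|+C\mu_0\sup(A+B)+C\Phi.
\end{align*}
We now fix $\mu_0$ so small that the middle term can be absorbed. This proves \eqref{eq:inhom} for $Z$. When $F=0$, the same argument applied to $e^{\kappa t}A$ and $e^{\kappa t}B$, starting from the time $s$, proves \eqref{eq:hom} for $Z$.

\emph{Step 2: the pair $Z$, while $\mu\geq\mu_0$.} Here \eqref{eq:hom} follows from Lemma~\ref{lem:short}. In this regime $\kappa t\geq\mu_0^2$, so that $e^{-\kappa(t-s)}\leq(s/t)^{\mu_0^2}$. Duhamel's formula, started at the time when $\mu=\mu_0$, then gives \eqref{eq:inhom} for $Z$.

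\emph{Step 3: the other components.} We use \eqref{eq:lin:1}, \eqref{eq:lin:3}, and the primitive of \eqref{eq:lin:3} in $z$. Since $\langle w_\perp\rangle=0$, \eqref{eq:Poincare} and \eqref{eq:commute} yield
\begin{align*}
D|\tilde\eta|+\tfrac12t|k||\tilde\eta|&\leq Ct|k||\tilde Z|+|\pi\tilde F|,\\
D\|\tilde u_\perp\|+\tfrac12(1+t|k|)\|\tilde u_\perp\|&\leq Ct|k||\tilde Z|+C|\tilde F|,\\
D\|\tilde w_\perp\|+\tfrac12(1+t|k|)\|\tilde w_\perp\|&\leq Ct|k|\big(|\tilde Z|+\|\tilde u_\perp\|\big)+|\tilde F|.
\end{align*}
We integrate these in order, using $|\pi\tilde F|\leq t|k|\Phi$ in the first and \eqref{eq:ODE} in the other two. This extends both bounds from $Z$ to $X$.
\end{proof}

\begin{proposition}[\bf Estimate for the linear problem]
\label{prop:linear}
Let $j\in\{2,3\}$. Given a force $F\in\YY^j$ and a value of $\pi X(0)$ for which the right side below is finite, the equation $\LL X=F$ has a unique solution in $\XX^j$, and
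\begin{align}
\|X\|_{\XX^j}\leq C_1\Big(\sum_ke^{\rho|k|}|\pi X_k(0)|+\|F\|_{\YY^j}\Big).
\label{eq:linear}
\end{align}
\end{proposition}

\begin{proof}
We argue mode by mode. By \eqref{eq:lin:1}--\eqref{eq:lin:3}, $\LL=t\partial_t+L+\mu^2+t|k|\mathcal A(t)$, where $\mathcal A$ is uniformly bounded. A bounded function $X$ is a solution with $\pi X(0)=(\eta^{\rm in},m^{\rm in})$ if and only if
\begin{align*}
X(t)=e^{-\nu|k|^2t}(\eta^{\rm in},m^{\rm in}G)+\int_0^te^{-\nu|k|^2(t-s)}(s/t)^L\big(F-s|k|\mathcal AX\big)(s)\frac{ds}{s}.
\end{align*}
The integral of $F$ converges, by the spectral gap \eqref{eq:Poincare} and since $\pi F=\OO(s)$. This Volterra equation has a unique bounded solution. It obeys \eqref{eq:inhom}; for $k=0$ this is immediate from the formula, the second term of $\Phi$ being absent.

We first gain the powers of $\lambda=1+\kappa t$. For $t\in[t_0/2,t_0]$, \eqref{eq:hom} gives
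\begin{align*}
|\tilde X(t)|\leq Ce^{-\kappa t_0/4}[\tilde X]_\infty+C\int_{t_0/4}^te^{-\kappa(t-s)}|\tilde F(s)|\frac{ds}{s}.
\end{align*}
On $[t_0/4,t_0]$ the weight $\lambda$ is comparable to $\lambda(t_0)$. By Young's inequality, the integral operator has norm $\OO(\lambda^{-1/2})$ from $L^2(ds/s)$ to $L^\infty$, and norm $\OO(\lambda^{-1})$ on $L^2(ds/s)$. Hence
\begin{align}
[\lambda^{j/2}\tilde X]_\infty+[\lambda^{(j+1)/2}\tilde X]_2\leq C[\tilde X]_\infty+C[\lambda^{(j-1)/2}\tilde F]_2.
\label{eq:weights}
\end{align}

Next we gain derivatives in $z$. Let $\Pi w=\langle w\rangle G$, and let $F^w$ be the second component of $F$. We write the equation for $w$ as
\begin{align*}
\mathcal T\tilde w:=\big(D+\tfrac12t|k|+L+\Pi+itk_1U\big)\tilde w=\tilde F^w+(1+t|k|)\mathcal K\tilde X.
\end{align*}
Here $\mathcal KX$ is a combination, with bounded coefficients, of $\Pi w$, $G'\Psi$, $Gu_\parallel$, and $Gu_\perp$. By \eqref{eq:ulin} and the identity $\partial_zu_\parallel=w_\parallel-\frac\mu2E_\mu*w_\parallel+\frac b2E_\mu*G'$, it gains one derivative uniformly in $\mu$:
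\begin{align}
\|\partial_z^{l+1}\mathcal KX\|\leq C\big(|\eta|+\|\partial_z^lw\|\big),\qquad 0\leq l\leq3.
\label{eq:smoothing}
\end{align}
For a small fixed $\theta>0$, consider the inner products $(f,f')_l=\sum_{p\leq l}\theta^{2p}(\DC^pf,\DC^pf')$, whose norms $\|f\|_l$ are equivalent to $\|\partial_z^lf\|$. For $l\leq4$, \eqref{eq:Poincare} and \eqref{eq:commute} give $((L+\Pi)f,f)_l\geq c\|f\|_{l+1}^2$. Since $[\DC,U]=G$, we also have $|\re(iUf,f)_l|\leq C\theta\|f\|_l^2\leq\frac14\|f\|_l^2$. Thus
\begin{align*}
\frac t2\frac d{dt}\|f\|_l^2+c\|f\|_{l+1}^2+\frac14t|k|\|f\|_l^2\leq\re(\mathcal Tf,f)_l.
\end{align*}
In particular, $\mathcal Tf=0$ has no nonzero solution which is bounded as $t\to0$, and $\mathcal T^{-1}$ is given by Duhamel's formula from $t=0$. We bound the right side either by $C\|\mathcal Tf\|_{l-1}\|f\|_{l+1}$, or by $\|\mathcal Tf\|_l\|f\|_l$. This shows that $w^I=\mathcal T^{-1}\tilde F^w$ and $w^{II}=\tilde w-w^I$ obey
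\begin{align*}
\big[\|w^I\|_j\big]_\infty+\big[\|w^I\|_{j+1}\big]_2&\leq C\big[\|\tilde F^w\|_{j-1}\big]_2,\\
\big[\|w^{II}\|_{l+1}\big]_\infty&\leq C\big[|\tilde\eta|+\|\tilde w\|_l\big]_\infty,\qquad 0\leq l\leq j,
\end{align*}
where the second line uses \eqref{eq:smoothing}. By induction on $l$,
\begin{align}
\big[\|\partial_z^j\tilde w\|\big]_\infty+\big[\|\partial_z^{j+1}\tilde w\|\big]_2\leq C[\tilde X]_\infty+C\big[|\tilde F|_{j-1}\big]_2.
\label{eq:derivatives}
\end{align}
The remaining terms in the norm are obtained by interpolating between \eqref{eq:weights} and \eqref{eq:derivatives}, by means of \eqref{eq:gauss}. We insert \eqref{eq:inhom} and sum over $k$ to conclude.
\end{proof}

\subsection{Bounds for the nonlinear terms}

\begin{lemma}[\bf Estimate for the nonlinearity]
\label{lem:nonlinear}
There are $r_0,C_2>0$ such that, if $j\in\{2,3\}$ and $\|X\|_{\XX^j},\|X'\|_{\XX^j}\leq r\leq r_0$, then
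\begin{align}
\|\NN(X)-\NN(X')\|_{\YY^j}\leq\frac{C_2r}{\beta}\|X-X'\|_{\XX^j}.
\label{eq:nonlinear}
\end{align}
\end{lemma}

\begin{proof}
The weight $e^{\tau|k|}$ is submultiplicative, and $\lambda_k^{1/2}$ is subadditive in $k$. When a total order $l+1$ is shared between two factors, at least one of them has order at most $l$, and we measure that one in $[\,\cdot\,]_\infty$. Hence, for $0\leq l\leq3$,
\begin{align}
\|ff'\|_{\MM^l}\leq C\|f\|_{\MM^l}\|f'\|_{\MM^l},\qquad \|ff'\|_{\XX^l}\leq C\|f\|_{\MM^l}\|f'\|_{\XX^l}.
\label{eq:algebra}
\end{align}
On both scales, $\partial_z$ and $\delta\nabla$ lower the index by one, and $\beta t\nabla$ lowers it by two. Let $\varpi=(1+z^2)^{1/2}$. By \eqref{eq:gauss}, multiplication by $\varpi$ maps $\XX^l$ to $\XX^{l-1}$. The operator $\varpi^{-1}\II$ is bounded on $\MM^l$.

In \eqref{eq:BS} we let all $z$ derivatives fall on $\Omega$, and use \eqref{eq:symbols} and $\|\cdot\|_{L^1_z}\leq C\|\cdot\|$. The proof of \eqref{eq:algebra} then shows that $u$ and $n$ are sums over $p\geq0$ of multilinear terms, whose $\MM^j$ norms are at most $C^{p+1}\|\Omega\|_{\XX^j}\|\eta\|_{\MM^j}^p$.

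Up to constants, and factors of $\beta^{-1}$, the terms on the right sides of \eqref{eq:S:1}--\eqref{eq:S:2} are
\begin{equation}
\begin{gathered}
\beta t\nabla\langle Gn\rangle,\qquad |\eta|^2\partial_z^2\Omega,\qquad \eta\cdot\delta\nabla\partial_z\Omega,\qquad \beta t\nabla(u\cdot\Omega),\qquad (\beta t\dv u)\,\Omega,\\
\big(\varpi^{-1}\II\beta t\dv u\big)\,\varpi\partial_z\Omega,\qquad (\beta t\curl\Omega)\,u^\perp,\qquad \big(\partial_z^{-1}\beta t\curl\Omega\big)\,\partial_zu^\perp.
\end{gathered}
\label{eq:list}
\end{equation}
No factor loses more than two indices. Thus each term is bounded in the norm of index $j-2$, which dominates the first part of the $\YY^j$ norm. The image of the right sides under $\pi$ is $t\nabla(\langle Gn\rangle,-\langle u\cdot\Omega\rangle)$. Therefore the second part of the $\YY^j$ norm is controlled by $\beta^{-1}$ times the $\MM^0$ norms of $\langle Gn\rangle$ and $\langle u\cdot\Omega\rangle$.

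Finally we substitute $\Omega=Ge_1+w$, and note that $\|G\|_{\XX^j}\leq C$. We find that $\NN$ is a sum over $p\geq2$ of $p$-linear maps from $\XX^j$ to $\YY^j$, with norms at most $\beta^{-1}C^p$. This implies \eqref{eq:nonlinear}.
\end{proof}

\subsection{Choice of the constants}

We set $C_0=2C_1$ and $C_*=\max\{1,\,32C_1^2C_2,\,2C_1/r_0\}$. For $\eps\leq1/(2C_*)$ and $\beta=C_*\eps/4$, the radius $r=2C_0\eps$ then obeys
\begin{align}
r\leq r_0,\qquad \frac{C_1C_2r}{\beta}\leq\frac12.
\label{eq:constants}
\end{align}

\section{Stability and uniqueness}
\label{sec:unique}

Let $X$ and $X'$ lie in the ball of radius $2C_0\eps$ in $\XX^j$, with $\pi X(0)=\pi X'(0)$. Assume that $X$ solves \eqref{eq:abstract}, while $\LL X'=\NN(X')+F$. We apply \eqref{eq:linear} to the difference, and absorb the nonlinear terms using \eqref{eq:nonlinear} and \eqref{eq:constants}. The result is
\begin{align}
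\|X-X'\|_{\XX^j}\leq2C_1\|F\|_{\YY^j}.
\label{eq:stable}
\end{align}
The case $F=0$ is the uniqueness statement of Theorem~\ref{thm:rigorous}.

For two bounded solutions $\bu,\bu'$ of \eqref{eq:NS} with the same datum, the usual energy estimate gives
\begin{align*}
\frac d{dt}\|\bu-\bu'\|_{L^2}^2\leq C\nu^{-1}\|\bu\|_{L^\infty}^2\|\bu-\bu'\|_{L^2}^2,
\end{align*}
so that they coincide. To compare velocities in $L^2$ we shall use the next observation. With $\mathbf f=0$, it also shows that $\SC[h]f$ is uniquely defined.

\begin{lemma}[\bf Projection bound]
\label{lem:projection}
Let $\mathbf w$ be a bounded divergence free field on $\DD$, with zero flux through horizontal planes. If $\mathbf w$ differs from $\mathbf f\in L^2(\DD)$ by a gradient, then $\|\mathbf w\|_{L^2}\leq\|\mathbf f\|_{L^2}$.
\end{lemma}

\begin{proof}
The difference between $\mathbf w$ and the Leray projection of $\mathbf f$ is the gradient of a harmonic function, and lies in $L^\infty+L^2$. Its modes $k\neq0$ are combinations of $e^{\pm|k|y}$, so they vanish. Its zero mode is a constant vertical vector, which vanishes by the flux condition.
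\end{proof}

\section{Existence and the inviscid limit}
\label{sec:exist}

\subsection{Solutions of the layer equations}

Take $j=3$ and $\rho=\tau_0$. To a pair $X$ we associate the solution $X'$ of $\LL X'=\NN(X)$ with $\pi X'(0)=(\nabla h_0,\gamma_0-e_1)$. By \eqref{eq:small}, \eqref{eq:linear}, \eqref{eq:nonlinear}, and \eqref{eq:constants}, this map is a contraction of the closed ball of radius $C_0\eps$ in $\XX^3$. It preserves real-valued functions. Its fixed point is the solution $X^\nu$ in \eqref{eq:uniform}.

\subsection{Convergence of the profile}

By \eqref{eq:uniform}, it suffices to prove \eqref{eq:converge} when $\nu T\leq(\beta\tau_0)^2$. In this subsection we use the norms associated with this $\nu$, and with the smaller radius $\rho=(1-\beta)\tau_0$. Since
\begin{align*}
(1+\nu T|k|^2)^{3/2}e^{-\beta\tau_0|k|}\leq2,
\end{align*}
both $X^\nu$ and $X^0$ lie in the ball of radius $2C_0\eps$ in $\XX^2$. Likewise, $X^0$ and its first two derivatives in $x$ have $\XX^3$ norms at most $K$.

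The pair $X^0$ solves the equations with viscosity $\nu$, up to a force $F$. One part of $F$ consists of $\delta^2\Delta X^0$ and $2\delta\,\eta^0\cdot\nabla\partial_z\Omega^0$. Its $\YY^2$ norm is at most $K\sqrt\nu$, because the first term carries the factor $\nu t$ and the second is annihilated by $\pi$.

The other part comes from replacing $\SC_{0\pm}$ by $\SC_{\delta(z-z')}$ in \eqref{eq:BS}. By \eqref{eq:symbols}, this changes each multilinear map by at most
\begin{align}
C^{p+1}\delta\,\varpi(z)\varpi(z')\,(|k^0|+\dots+|k^p|).
\label{eq:consistency}
\end{align}
Since $\|\varpi f\|_{L^1_z}\leq C\|f\|$, the resulting changes of $u$ and $n$ are equal to $\varpi$ times a function of $\MM^2$ norm at most $K\sqrt\nu$. We insert them in the terms \eqref{eq:list}, and move the additional weight $\varpi$ onto the factor containing $\Omega^0$. This is possible because $\Omega^0\in\XX^3$, and because $\varpi^{-2}\II\varpi$ is bounded on $\MM^0$. Hence $\|F\|_{\YY^2}\leq K\sqrt\nu$.

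Now \eqref{eq:stable} with $j=2$ yields \eqref{eq:converge}, since $\tau(t)\geq\beta\tau_0$. This completes the proof of Theorem~\ref{thm:rigorous}.

\subsection{The Birkhoff-Rott solution}

Define $h^\nu$ by \eqref{eq:h}, so that $\nabla h^\nu=\eta^\nu$, and let $\gamma^\nu=\langle\Omega^\nu\rangle$. Write $(h,\gamma)=(h^0,\gamma^0)$. For $\nu=0$, Lemma~\ref{lem:BS} gives
\begin{align*}
u=\bar u+\tfrac12J\sgn*\Omega^0,\qquad n=\bar v-\nabla h\cdot\bar u.
\end{align*}
As $J$ is symmetric and $\sgn$ is odd, we have $\langle u\cdot\Omega^0\rangle=\bar u\cdot\gamma$. Thus \eqref{eq:h} and \eqref{eq:mass} reduce to \eqref{eq:BR}, and $(h,\gamma)$ is the desired analytic solution.

By \eqref{eq:converge} and \eqref{eq:consistency}, the time derivatives given by \eqref{eq:h} and \eqref{eq:mass} differ from their values at $\nu=0$ by $\OO(\sqrt\nu)$, in the analytic norm with radius $\beta\tau_0/2$. The initial values agree, and so
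\begin{align}
\sum_ke^{\beta\tau_0|k|/2}\big(|h^\nu_k-h_k|+|\gamma^\nu_k-\gamma_k|\big)\leq K\sqrt\nu\,t\leq K\delta.
\label{eq:sheets}
\end{align}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\nu\in(0,1]$, and define $\bu^\nu$ by \eqref{eq:BS}, with $z=(y-h^\nu)/\delta$. It is bounded, by Lemma~\ref{lem:BS}. From \eqref{eq:uniform}, \eqref{eq:gauss}, and \eqref{eq:sheets} we obtain
\begin{align}
\sum_k\big((1+|k|)|\Omega^\nu_k(t,z)|+|\zeta_k^\nu(t,z)|\big)\leq Ke^{-z^2/8},\qquad e^{-z^2/8}\leq K\GG.
\label{eq:tails}
\end{align}
In view of \eqref{eq:divcurl}, this proves the vorticity bound in \eqref{eq:pointwise}.

For the velocity we write
\begin{align*}
\bu^\nu-\SC[h^\nu]\gamma^\nu=\int_\RR\big(\SC_{\delta(z-z')}-\SC_{\delta z}\big)\Omega^\nu(z')\,dz'.
\end{align*}
When $|z'|<|z|$, the numbers $z-z'$ and $z$ have the same sign, and by \eqref{eq:symbols} this region contributes at most $K\delta$. The rest contributes at most $K\GG$, by \eqref{eq:tails}. Next, Lemma~\ref{lem:BS} and \eqref{eq:sheets} show that $\SC[h^\nu]\gamma^\nu-\SC[h]\gamma$ is at most $K\delta$, except between the two graphs. There it is bounded, and $\GG\geq1/K$. This completes the proof of \eqref{eq:pointwise}.

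By \eqref{eq:mass} and \eqref{eq:sheets}, $\gamma^\nu-\gamma=\nabla\Gamma$, with $\|\Gamma\|_{C^1}\leq K\delta$. Let $\chi(y)$ be a smooth function which equals $\pm\frac12$ for large $\pm y$. Up to a gradient, $\bu^\nu-\bu^E$ is the sum of the two fields
\begin{align*}
\tfrac12\big((\sgn*\Omega^\nu)(z)-\sgn(y-h)\gamma^\nu,\,0\big)\qquad\mbox{and}\qquad \tfrac12\sgn(y-h)(\nabla\Gamma,0)-\bn(\chi\Gamma).
\end{align*}
The first is bounded by $K\GG$. The second is bounded by $K\delta$, and is supported in a fixed slab. Since $\|\GG\|_{L^2}\leq C\delta^{1/2}$, Lemma~\ref{lem:projection} gives \eqref{eq:L2}.

It remains to check that $\bu^\nu$ is a bounded solution. The argument just given also shows that $\|\bu^E(t)-\bu_0\|_{L^2}\leq K\sqrt t$, so the initial datum is attained. It shows as well that $\bu^\nu-\chi(y)(\gamma_*,0)\in L^2$, where $\gamma_*$ is the mean of $\gamma^\nu$, which is constant by \eqref{eq:mass}. Therefore $\|\bn\bu^\nu\|_{L^2}^2\leq K+C\|\bn\times\bu^\nu\|_{L^2}^2\leq K(\nu t)^{-1/2}$, which is integrable in time.

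Finally, consider the distribution $\mathbf r=\partial_t\bu^\nu+(\bn\times\bu^\nu)\times\bu^\nu-\nu\bn^2\bu^\nu$. Equation \eqref{eq:S:2} is equivalent to \eqref{eq:xi}, so the horizontal components of $\bn\times\mathbf r$ vanish. As $\bn\times\mathbf r$ is divergence free, its vertical component is independent of $y$. It tends to zero in distributions as $y\to\infty$, because the vorticity does. Hence $\mathbf r$ is curl free. The $x$-average of its horizontal part is then independent of $y$. It also tends to zero as $y\to\infty$, since the $x$-average of $u^\nu$ tends to the constant $\gamma_*/2$. Thus $\mathbf r$ is a gradient on $\DD$, and $\bu^\nu$ solves \eqref{eq:NS}. \qed

\section{Optimality of the time}
\label{sec:sharp}

The following statement is a time reversed form of the construction of Duchon and Robert~\cite{DR88}; see also~\cite{CO89}. We include the short proof in order to keep track of the constant.

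\begin{proposition}[\bf Loss of regularity]
\label{prop:sharp}
Let $\tau_0,\eps>0$ and $T'>2\tau_0/(1+\eps)$. There is a planar solution of \eqref{eq:BR} on $[0,T']$, with data obeying \eqref{eq:small}, which is analytic in $x$ for $t<T'$, and for which $h(T')\notin C^2$.
\end{proposition}

\begin{proof}
Choose $q\in[1,1+\eps)$ and $\sigma<\frac12$ such that $S=qT'$ obeys $\sigma S\geq\tau_0$. For planar sheets, $\eta$ and $\gamma$ are scalars, and we set $X^\pm=\eta\mp(\gamma-1)$. By \eqref{eq:triangular} and Lemma~\ref{lem:BS}, the system \eqref{eq:BR} reads
\begin{align*}
\partial_tX^\pm_k=\pm\tfrac12|k|X_k^\pm+ik\mathcal F^\pm_k(X),
\end{align*}
where $\mathcal F^\pm$ is a sum over $p\geq2$ of $p$-linear Fourier multipliers bounded by $C^p$. Let $\eta^*\notin C^1$ be a real function of mean zero, with $\sum_k|\eta_k^*|$ small. Consider the equations
\begin{align*}
X_k^-(t)&=\int_0^te^{-|k|(t-s)/2}\,ik\mathcal F_k^-\,ds,\\
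X_k^+(t)&=e^{-|k|(S-t)/2}\big(2\eta^*_k-X_k^-(S)\big)-\int_t^Se^{-|k|(s-t)/2}\,ik\mathcal F_k^+\,ds,
\end{align*}
where $X_k^-(S)$ stands for the first integral at $t=S$. We solve them in the Banach algebra with norm $\sum_k\sup_{0\leq t\leq S}e^{\sigma(S-t)|k|}|X_k(t)|$. On this space both integral operators have norm at most $(\frac12-\sigma)^{-1}$. The contraction principle gives a solution, whose norm tends to zero with that of $\eta^*$. It is analytic for $t<S$, and $\eta(S)=\eta^*$.

The pair $(h,q\gamma)(qt)$ also solves \eqref{eq:BR}. Its initial value obeys \eqref{eq:small} when $\eta^*$ is small enough, because $\sigma S\geq\tau_0$ and $q-1<\eps$. At time $T'$ its slope is $\eta^*$.
\end{proof}

\end{document}
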